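\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{An interior-point method with cube-root iteration complexity\\ for convex quadratically constrained programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barrier methods solve a convex program with $m$ quadratic constraints to accuracy $\epsilon$ by forming and factoring $\cO(\sqrt m\log(1/\epsilon))$ Newton matrices. This bound has stood since about 1990. We give an interior-point method that needs only $\cO(m^{1/3}\log^{7/3}m\,\log(1/\epsilon))$ such matrices, with no assumption on the structure or conditioning of the constraints. Each matrix is used with $\cO(m)$ right-hand sides and followed by a convex minimization in $\cO(m)$ variables. On dense data this extra work costs, up to logarithms, no more than forming the matrix. In dimension $d$, the arithmetic cost therefore falls from $\tO(m^{1/2}(md^2+d^\omega))$ to $\tO(m^{1/3}(md^2+d^\omega))$. We also prove that the exponent $1/3$ is optimal among deterministic algorithms that access the constraints through Newton systems and matrix-vector products.
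\end{abstract}

\section{Introduction}

Convex quadratically constrained programs were among the first nonlinear problems for which interior-point methods (IPMs) were shown to run in polynomial time \cite{Jarre,MS91,NN}. With $m$ constraints, these methods take on the order of $\sqrt m$ Newton steps per digit of accuracy. Whether the square root can be improved without making the steps more expensive is a long-standing question in the theory of IPMs. We answer it for this class of problems.

\subsection{Convex quadratic constraints in machine learning}

In many applications each constraint involves a large matrix, and the running time is spent on combining and factoring these matrices. Here are two examples.

\paragraph{Worst-group regression}
Given data $(A_j,y_j)$ from $m$ groups, one seeks the linear model whose largest group loss is smallest \cite{MP}:
\begin{equation}\label{eq:group}
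\min_x\ \max_{1\le j\le m}\|A_jx-y_j\|^2 .
\end{equation}

\paragraph{Kernel learning}
One can learn a kernel as a convex combination of given kernel matrices $K_1,\dots,K_m$ \cite{Lanckriet}. For ridge regression with labels $y$ and parameter $\rho>0$, duality turns this task into
\[
\min_{x,t}\ t-2y^Tx\quad\text{s.t.}\quad x^T(K_j+\rho I)x\le t,\quad j=1,\dots,m .
\]
The matrices $K_j$ are dense, and their order is the number of samples.

\medskip
With an epigraph variable, both examples take the form
\begin{equation}\label{eq:qcp}
f^*\doteq\min_{x\in\R^d}\ c^Tx\quad\text{s.t.}\quad s_j(x)\doteq\beta_j+b_j^Tx-x^TQ_jx\ge0,\quad j=1,\dots,m,
\end{equation}
where each $Q_j$ is positive semidefinite. We assume throughout that \eqref{eq:qcp} has an optimal solution $x^*$ and that its feasible set contains no line. The latter means that $\sum_j(Q_j+b_jb_j^T)\succ0$.

The Hessian of the barrier $-\sum_j\ln s_j$ is a positive combination of the $Q_j$ plus $m$ rank-one terms. We call any such matrix a \emph{Newton matrix}. On dense data, forming and inverting one takes $\cO(md^2+d^\omega)$ operations, where $\omega$ is an admissible exponent for matrix multiplication.

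\subsection{Our contributions}

We determine the number of Newton matrices that a deterministic method needs for \eqref{eq:qcp}, up to logarithmic factors. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering\small
\caption{Cost of reaching accuracy $\epsilon$. Here $\tO$ hides logarithms of $m$, $1/\epsilon$ and the starting data.}\label{tab}
\smallskip
\begin{tabular}{l|c|c|c}
\hline
method & problem & Newton matrices & operations on dense data\\
\hline
barrier methods \cite{Jarre,MS91,NN} & \eqref{eq:qcp} & $\tO(m^{1/2})$ & $\tO(m^{1/2}(md^2+d^\omega))$\\
smoothing and acceleration \cite{MP} & \eqref{eq:group} & $\tO(\min\{m,d\}^{1/3}\epsilon^{-2/3})$ & --\\
Theorem~\ref{thm:main} & \eqref{eq:qcp} & $\tO(m^{1/3})$ & $\tO(m^{1/3}(md^2+d^\omega))$\\
Theorem~\ref{thm:lower} (lower bound) & \eqref{eq:qcp} & $\Omega(m^{1/3})$ & --\\
\hline
\end{tabular}
\end{table}

\begin{itemize}
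\item We solve \eqref{eq:qcp} to high accuracy with $\tO(m^{1/3})$ Newton matrices (Theorem~\ref{thm:main}). As far as we know, this is the first improvement of the exponent $1/2$ for general instances with $m\le d$.
\item On dense data, the work per matrix is that of a barrier iteration up to logarithmic factors. The gain of $m^{1/6}$ therefore carries over to the arithmetic cost.
\item We show that every deterministic algorithm needs $\Omega(m^{1/3})$ Newton matrices in high dimension (Theorem~\ref{thm:lower}). This holds already at constant relative accuracy, with exact solves and any prescribed number of right-hand sides.
\end{itemize}

The method treats the two parts of the barrier Hessian differently. From a roughly central point, $x^*$ lies at distance $\cO(\sqrt m)$ in the part made of the $Q_j$. Its distance in the rank-one terms can be of order $m$. We shrink those terms by a factor of order $m$, which gives a local norm in which the whole distance is $\cO(\sqrt m)$. A quadratic model is not accurate on the unit balls of this norm. However, once the barrier is replaced by an exponential penalty, the inaccuracy is confined to $m$ linear forms, and we handle it in a problem with $m+1$ variables. Momentum then covers the distance in about $(\sqrt m)^{2/3}$ steps.

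The result has limits. When all $Q_j$ vanish, the small problem is as large as the original one, so we gain nothing for linear programming. General second-order cone programs are not covered. Our bounds are for real arithmetic, and we have not optimized the constants.

\subsection{Related work}

\paragraph{Interior-point methods}
The square-root bound was proved for linear programs by Renegar \cite{Renegar}, for quadratic constraints in \cite{Jarre,MS91}, and for self-concordant barriers in \cite{NN}. Lee and Sidford \cite{LS} replaced the number of constraints of a linear program by the rank of its constraint matrix. Smaller exponents are known for structured problems, such as unit-capacity flows \cite{Madry,KLS} and problems defined by M-matrices \cite{Vladu}. Another line of work keeps the square root and lowers the amortized cost of an iteration when the constraints act on small blocks \cite{CLS,LSZ}. Our outer iteration borrows from two classical ideas: wide neighborhoods of the central path \cite{Wright} and exponential multiplier methods \cite{TB}.

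\paragraph{Accelerated least-squares methods}
The exponent $1/3$ appeared in the approximate maximum flow algorithm of Christiano et al.\ \cite{CKMST}. It was later obtained for $\ell_\infty$ and grouped regression \cite{CMMP,EV,ball,MP}. These methods use a constant number of right-hand sides per matrix, but their cost is polynomial in $1/\epsilon$. For $\ell_p$ regression with fixed $1<p<\infty$, iterative refinement gives high accuracy \cite{AKPS}, and our Lemma~\ref{lem:model} follows that pattern. Our momentum scheme is a variant of Monteiro--Svaiter acceleration \cite{MSv}. Its exponent $2/3$ is that of ball acceleration \cite{ball}, and the damping argument that avoids a line search comes from \cite{CHJJS}. Our lower bound uses the resisting-oracle technique of \cite{NY}.

\section{Notation and preliminaries}

We write $\|\cdot\|$ for the Euclidean norm, $\|h\|_Q^2\doteq h^TQh$ for $Q\succeq0$, and $[t]_+\doteq\max\{t,0\}$. Sums over $j$ run from $1$ to $m$. Let
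\[
\Omega^\circ\doteq\{x:s_j(x)>0\ \text{for all } j\},\qquad N\doteq1000m,\qquad\theta\doteq\frac1{2\ln N},\qquad\xi\doteq N^{-4}.
\]
Note that $\ln N>6$ and $\theta<1/12$. An \emph{$\epsilon$-solution} of \eqref{eq:qcp} is a feasible $x$ with $c^Tx-f^*\le\epsilon$. Arithmetic operations, roots, exponentials and logarithms have unit cost.

\subsection{Newton queries}

The data $c$, $b_j$ and $\beta_j$ are given explicitly. The matrices $Q_j$ are accessed as follows.

\begin{definition}
A \emph{Newton query of width $n$} consists of weights $\alpha_1,\dots,\alpha_m>0$ and vectors $a_1,\dots,a_m,r_1,\dots,r_n\in\R^d$. Its answer contains all products $Q_jr_i$. If
\[
H=\sum_j\alpha_jQ_j+\sum_ja_ja_j^T
\]
is nonsingular, the answer also contains $H^{-1}r_1,\dots,H^{-1}r_n$.
\end{definition}

A barrier iteration takes two queries, one for the gradients and one for the step. The number of queries is informative when $d$ is much larger than the width. Our operation counts hold for all $m$ and $d$, and they charge for the products and solves that are actually used.

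\subsection{A local norm and a potential function}

For $x\in\Omega^\circ$, set $a_j\doteq\nabla s_j(x)/s_j(x)$ and $P_j\doteq Q_j/s_j(x)$. The slacks relative to $x$ are
\begin{equation}\label{eq:sigma}
\sigma_j(z)\doteq s_j(z)/s_j(x)=1+a_j^T(z-x)-\|z-x\|_{P_j}^2 .
\end{equation}
We use the local norm and dual norm
\begin{equation}\label{eq:norm}
\|h\|_x\doteq\|h\|_G,\qquad\|h\|_x^*\doteq\|h\|_{G^{-1}},\qquad G\doteq\sum_jP_j+\frac1N\sum_ja_ja_j^T .
\end{equation}
The matrix $G$ is positive definite because the feasible set contains no line.

For $\mu>0$, the analysis uses the potential
\begin{equation}\label{eq:V}
V_\mu(x)\doteq\frac{c^Tx-f^*}{\mu}+\cI(x),\qquad\cI(x)\doteq\sum_j\frac{s_j(x^*)+\|x-x^*\|_{Q_j}^2}{s_j(x)} .
\end{equation}
Both terms are nonnegative on $\Omega^\circ$. The function $V_\mu$ is convex there. Indeed, each $s_j$ is concave, and for $\kappa\ge0$ the map $(h,t)\mapsto(\kappa+\|h\|_Q^2)/t$ is convex and nonincreasing in $t>0$. The algorithm never evaluates $V_\mu$.

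\section{An accelerated interior-point method}\label{sec:method}

We make the following assumption on the starting data.

\begin{assumption}\label{asp}
We are given $x^0\in\Omega^\circ$ and numbers $\Delta>0$ and $M\ge1$ such that $c^Tx^0-f^*\le\Delta$ and the point $x^0-(x^*-x^0)/M$ is feasible.
\end{assumption}

\begin{remark}
If the Euclidean ball of radius $r$ around $x^0$ is feasible and $\|x^*-x^0\|\le R$ with $R\ge r$, one can take $M=R/r$. Our bounds depend on $M$ and $\Delta$ only logarithmically, as the bounds for barrier methods do.
\end{remark}

Define a truncated exponential penalty $\psi$ by
\[
w(t)\doteq\min\{e^{6-t},8N\},\qquad\psi(t)\doteq\int_t^\infty w(t')\,dt' .
\]
The function $\psi$ is positive, decreasing and convex, and $\psi'=-w$. Moreover,
\begin{equation}\label{eq:w}
w(t')\le e^{|t-t'|}w(t),\qquad(t+1)w(t)\le e^6<404\qquad\forall t,t'\in\R .
\end{equation}
Given $x\in\Omega^\circ$ and $\mu>0$, let
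\begin{equation}\label{eq:Phi}
\Phi(z)\doteq\frac{c^T(z-x)}\mu+\sum_j\psi(\sigma_j(z))+\|z-x\|_x^2 .
\end{equation}
This function is continuously differentiable on $\R^d$ and $2$-strongly convex in $\|\cdot\|_x$. We denote its minimizer by $\bar z$. The point $\bar z$ may be infeasible, so Algorithm~\ref{alg:outer} moves only part of the way toward it.

\begin{algorithm}[h]
\caption{The outer iteration}\label{alg:outer}
\begin{algorithmic}
\State \textbf{Input:} $x^0\in\Omega^\circ$ and $\mu_0>0$.
\For{$k=0,1,2,\dots$}
\State With $\Phi$ defined by $(x,\mu)=(x^k,\mu_k)$, use Algorithm~\ref{alg:mom} to find $z^k$ with $\Phi(z^k)-\Phi(\bar z)\le N^{-3}$.
\State Set $x^{k+1}=x^k+\frac\theta2(z^k-x^k)$ and $\mu_{k+1}=(1-\theta/5)\mu_k$.
\EndFor
\end{algorithmic}
\end{algorithm}

The next lemma shows that the bound $V_\mu(x)\le N$ is preserved. We prove it in Section~\ref{pf:outer}.

\begin{lemma}\label{lem:outer}
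Let $x\in\Omega^\circ$ and $V_\mu(x)\le N$.
\begin{enumerate}[{\rm(i)}]
\item We have $\Phi(x)-\Phi(\bar z)\le N\ln N$.
\item If $\Phi(z)-\Phi(\bar z)\le N^{-3}$, then $x^+\doteq x+\frac\theta2(z-x)$ lies in $\Omega^\circ$ and $V_{(1-\theta/5)\mu}(x^+)\le N$.
\end{enumerate}
\end{lemma}

Thus $\cO(\ln N)$ outer iterations halve $\mu$, and it remains to minimize $\Phi$. In Sections~\ref{sec:model}--\ref{sec:mom} we fix $x\in\Omega^\circ$ and $\mu>0$ with $V_\mu(x)\le N$.

\subsection{Model steps}\label{sec:model}

For $y\in\R^d$ and $\Lambda\ge2$, let
\[
\Psi_\Lambda(z)\doteq\Phi(z)+\frac\Lambda2\|z-y\|_x^2 .
\]
Denote its minimizer by $z_\Lambda$ and its minimum by $\Psi_\Lambda^*$. Around a point $z$ we use the model
\begin{align}
\cM(h)\doteq{}&\frac{c^T(z+h-x)}\mu+\|z+h-x\|_x^2+\frac\Lambda2\|z+h-y\|_x^2\nonumber\\
&+\sum_j\Big[\frac12\psi\big(\sigma_j(z)+2\nabla\sigma_j(z)^Th\big)+\frac12\psi(\sigma_j(z))+2w(\sigma_j(z))\|h\|_{P_j}^2\Big].\label{eq:model}
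\end{align}
A \emph{model step} replaces $z$ by $z+h$, where $h$ is any vector with $\cM(h)\le\min\cM+\xi$. The following two lemmas give the progress and the cost of a model step. They are proved in Section~\ref{pf:model}.

\begin{lemma}\label{lem:model}
If $\Psi_\Lambda(z)-\Psi_\Lambda^*\le\Lambda/8$, then a model step satisfies
\[
\Psi_\Lambda(z+h)-\Psi_\Lambda^*\le\tfrac34\big(\Psi_\Lambda(z)-\Psi_\Lambda^*\big)+\xi\le\Lambda/8 .
\]
\end{lemma}

\begin{lemma}\label{lem:cost}
Suppose that $\|z-x\|_x\le N$, $\|z-y\|_x\le2$ and $\Lambda\le2N^3$. Then a model step can be computed deterministically with $\cO(1)$ Newton queries of width at most $m+1$, of which only one is used for solves. On dense data it can be computed with $\cO(md^2\ln^{\cO(1)}N+d^\omega)$ expected operations.
\end{lemma}

\subsection{Proximal steps}

Lemma~\ref{lem:model} needs a good starting point. Algorithm~\ref{alg:prox} obtains one by starting with a large $\Lambda$ and halving it. It stops when $\Lambda$ reaches a target $\lambda$ or when the iterate has moved a constant distance from $y$.

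\begin{algorithm}[h]
\caption{$\mathrm{Prox}(y,\lambda)$}\label{alg:prox}
\begin{algorithmic}
\State Set $z=y$ and $\Lambda=2^J\lambda$, where $J\ge0$ is the least integer with $2^J\lambda\ge N^3$.
\Loop
\State Apply $12$ model steps for $\Psi_\Lambda$ to $z$.
\State If $\Lambda=\lambda$ or $\|z-y\|_x>1/5$, leave the loop. Otherwise, halve $\Lambda$.
\EndLoop
\State Apply $\lceil25\ln N\rceil$ more model steps for $\Psi_\Lambda$ and return $z$.
\end{algorithmic}
\end{algorithm}

Its guarantee is as follows; see Section~\ref{pf:prox} for the proof.

\begin{lemma}\label{lem:prox}
Let $\|y-x\|_x\le N/2$ and $2\le\lambda\le N^3$. Then Algorithm~\ref{alg:prox} takes $\cO(\ln N)$ model steps, and each meets the conditions of Lemma~\ref{lem:cost}. The final values of $z$ and $\Lambda\ge\lambda$ satisfy
\begin{equation}\label{eq:three}
\Psi_\Lambda(z)+\frac\Lambda2\|u-z\|_x^2\le\Psi_\Lambda(u)+5\Lambda\xi\qquad\forall u\in\R^d .
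\end{equation}
Moreover, $\Lambda=\lambda$ or $\|z-y\|_x\ge1/12$.
\end{lemma}

\subsection{Proximal steps with momentum}\label{sec:mom}

Algorithm~\ref{alg:mom} minimizes $\Phi$ in epochs. Each epoch halves an upper bound $E$ on the error and has length of order $\lceil E^{1/3}\rceil$.

\begin{algorithm}[h]
\caption{Minimization of $\Phi$}\label{alg:mom}
\begin{algorithmic}
\State Set $u=x$ and $E=N\ln N$.
\While{$E>N^{-3}$}
\State Set $T=\lceil(72E)^{1/3}\rceil$ and $v=u$.
\For{$i=1,\dots,5T$}
\State Set $y=(1-1/T)u+v/T$ and $z=\mathrm{Prox}(y,2T^2)$.
\State Replace $v$ by $v+T(z-y)$. If $\Phi(z)<\Phi(u)$, replace $u$ by $z$.
\EndFor
\State Halve $E$.
\EndWhile
\State Return $u$.
\end{algorithmic}
\end{algorithm}

The next lemma is proved in Section~\ref{pf:mom}.

\begin{lemma}\label{lem:mom}
Algorithm~\ref{alg:mom} returns $u$ with $\Phi(u)-\Phi(\bar z)\le N^{-3}$. It takes $\cO(N^{1/3}\ln^{4/3}N)$ model steps, and each meets the conditions of Lemma~\ref{lem:cost}.
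\end{lemma}

\subsection{Iteration complexity}\label{sec:complexity}

We first treat a roughly central starting point and then a general one. The results of this subsection are proved in Section~\ref{pf:main}.

\begin{theorem}\label{thm:central}
Let $x^0\in\Omega^\circ$ satisfy $\cI(x^0)\le500m$ and $c^Tx^0-f^*\le\Delta$, and let $0<\epsilon\le\Delta$. Then Algorithm~\ref{alg:outer} with $\mu_0=2\Delta/N$ reaches an $\epsilon$-solution after $\lceil10\ln N\ln(2\Delta/\epsilon)\rceil$ iterations. The total number of model steps is $\cO(m^{1/3}\ln^{7/3}(2m)\ln(2\Delta/\epsilon))$.
\end{theorem}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{asp}, for every $0<\epsilon\le\Delta$, a deterministic algorithm finds an $\epsilon$-solution of \eqref{eq:qcp} with
\[
\cO\Big(m^{1/3}\ln^{7/3}(2m)\,\ln\frac{2M\Delta}\epsilon\Big)
\]
Newton queries of width $\cO(m)$. On dense data, it has an implementation whose expected number of operations is
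\[
\cO\Big(m^{1/3}(md^2+d^\omega)\ln^{\cO(1)}(2m)\,\ln\frac{2M\Delta}\epsilon\Big).
\]
\end{theorem}

For worst-group regression no starting data are needed.

\begin{corollary}\label{cor:group}
Let $\sum_jA_j^TA_j\succ0$ and $\epsilon\in(0,1)$. Then \eqref{eq:group} can be solved within a factor $1+\epsilon$ by one least-squares solve and $\cO(m^{1/3}\ln^{7/3}(2m)\ln(2m/\epsilon))$ model steps.
\end{corollary}

\section{A lower bound}

The exponent in Theorem~\ref{thm:main} cannot be reduced, even with wider queries. The proof is in Section~\ref{pf:lower}.

\begin{theorem}\label{thm:lower}
Let $m\ge192$, $n\ge1$, $T=\lfloor(m/3)^{1/3}\rfloor$ and $d\ge T(m+n+1)+2$. Consider a deterministic algorithm that makes at most $T/4-1$ Newton queries of width $n$. There is an instance of \eqref{eq:qcp} with
\[
\|c\|=1,\qquad s_j(x)=1-x^TQ_jx,\qquad I/m\preceq Q_j\preceq3I,
\]
on which its output $\hat x$ is infeasible or satisfies $c^T\hat x-f^*\ge|f^*|/2\ge1$.
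\end{theorem}

\begin{remark}
These instances satisfy Assumption~\ref{asp} with $x^0=0$, $M=1$ and $\Delta=\sqrt m$. Hence Theorems~\ref{thm:main} and~\ref{thm:lower} agree up to a polylogarithmic factor in $m$ for every $\epsilon<1$ with $1/\epsilon$ polynomial in $m$. We do not prove a lower bound for randomized algorithms or for the dependence on $\ln(1/\epsilon)$.
\end{remark}

\section{Proof of the main results}

We first collect some estimates in the local norm. By \eqref{eq:norm}, every $h\in\R^d$ satisfies
\begin{equation}\label{eq:dom}
\sum_j\|h\|_{P_j}^2\le\|h\|_x^2,\qquad|a_j^Th|\le\sqrt N\|h\|_x .
\end{equation}

\begin{lemma}\label{lem:aux}
Let $x\in\Omega^\circ$ and $V_\mu(x)\le N$.
\begin{enumerate}[{\rm(i)}]
\item $\|x-x^*\|_x^2\le2\cI(x)+1$.
\item $\|c\|_x^*/\mu\le2N^{3/2}$.
\item If $\|u-x\|_x\le N$, then $\|\nabla\sigma_j(u)\|_x^*\le3N$ for all $j$, and $\|\nabla\Phi(u)\|_x^*\le N^3/2$.
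\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $L_j\doteq\sigma_j(x^*)+\|x-x^*\|_{P_j}^2\ge0$, so that $\sum_jL_j=\cI(x)\le N$. By \eqref{eq:sigma}, $a_j^T(x^*-x)=L_j-1$. Therefore,
\[
\|x-x^*\|_x^2\le\cI(x)+\frac1N\sum_j(L_j^2+1)\le\cI(x)+\frac{\cI(x)^2+m}N\le2\cI(x)+1 .
\]

(ii) If $\|h\|_x\le1/(2\sqrt N)$, then $x-h$ is feasible by \eqref{eq:sigma} and \eqref{eq:dom}. Hence $c^Th\le c^Tx-f^*\le N\mu$.

(iii) We have $\nabla\sigma_j(u)=a_j-2P_j(u-x)$. By \eqref{eq:dom}, its dual norm is at most $\sqrt N+2N\le3N$. Since $w\le8N$ and $m=N/1000$, it follows that $\|\nabla\Phi(u)\|_x^*\le2N^{3/2}+24mN^2+2N\le N^3/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:outer}}\label{pf:outer}

\begin{proof}
Keep the notation $L_j$ from the previous proof, and set
\[
g\doteq\frac{c^Tx-f^*}\mu,\quad\bar g\doteq\frac{c^T\bar z-f^*}\mu,\quad\bar\sigma_j\doteq\sigma_j(\bar z),\quad\bar w_j\doteq w(\bar\sigma_j),\quad\bar L_j\doteq\sigma_j(x^*)+\|\bar z-x^*\|_{P_j}^2 .
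\]

\emph{Step 1: the optimality condition.}
Since $\sigma_j$ is quadratic, $\nabla\sigma_j(\bar z)^T(x^*-\bar z)=\bar L_j-\bar\sigma_j$. The identity $\nabla\Phi(\bar z)^T(\bar z-x^*)=0$ thus reads
\[
\bar g+\sum_j\bar w_j(\bar L_j-\bar\sigma_j)+\|\bar z-x\|_x^2+\|\bar z-x^*\|_x^2-\|x-x^*\|_x^2=0 .
\]
With Lemma~\ref{lem:aux}(i), this gives
\begin{equation}\label{eq:key}
\bar g+\sum_j\bar w_j(\bar L_j+1)+\|\bar z-x^*\|_x^2\le2\cI(x)+1+\sum_j\bar w_j(\bar\sigma_j+1).
\end{equation}

\emph{Step 2: the violation at $\bar z$ is logarithmic.}
Let $D\doteq\max_j[-\bar\sigma_j]_+$. By concavity of the $\sigma_j$, the point $(\bar z+Dx)/(1+D)$ is feasible. Hence $\bar g\ge-Dg\ge-DN$. We claim that
\begin{equation}\label{eq:D}
D\le\ln N-4 .
\end{equation}
This is clear if $D<2$. Otherwise, choose $i$ with $\bar\sigma_i=-D$. Bounding the other terms of the last sum in \eqref{eq:key} by \eqref{eq:w}, we get
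\[
(D-1)\bar w_i\le DN+2N+1+404m\le(D+3)N .
\]
So $\bar w_i\le5N<8N$. Then $e^{6+D}=\bar w_i\le5N$, which proves \eqref{eq:D}.

Since $e^2<8$, \eqref{eq:D} implies that $\bar w_j=e^{6-\bar\sigma_j}$ for every $j$. Also, $\Phi(x)=me^5\le N$ and $\Phi(\bar z)\ge\bar g-g\ge-(D+1)N$. Together with \eqref{eq:D}, these prove statement (i).

\emph{Step 3: an exact step lowers the potential.}
Let $\bar x\doteq x+\theta(\bar z-x)$. Fix $j$, and put
\[
\tau\doteq a_j^T(\bar z-x)-\theta\|\bar z-x\|_{P_j}^2,\qquad q\doteq(1-\theta)\|\bar z-x\|_{P_j}^2 .
\]
Then $\sigma_j(\bar x)=1+\theta\tau$ and $\bar\sigma_j=1+\tau-q$. By \eqref{eq:D}, $\tau\ge-\ln N$, so $\sigma_j(\bar x)\ge1/2$. In particular, $\bar x\in\Omega^\circ$. As $\theta\le1/12$, we obtain
\begin{equation}\label{eq:recip}
\frac1{\sigma_j(\bar x)}\le\frac1{1+4\theta}+2\theta[4-\tau]_+\le1-3\theta+2\theta[4-\tau]_+ .
\end{equation}
We bound the numerator $\ell\doteq\sigma_j(x^*)+\|\bar x-x^*\|_{P_j}^2$ in two ways. Convexity gives
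\[
\ell\le L_j+\theta\|\bar z-x^*\|_{P_j}^2 .
\]
Since $\|\bar x-\bar z\|_{P_j}^2\le q$, we also have
\[
\ell\le2(\bar L_j+q)\le2(\bar L_j+1)(1+q).
\]
Finally, $e^t\ge e[t]_+$ and $e^q\ge1+q$ yield
\[
\bar w_j=e\cdot e^{4-\tau}e^q\ge4[4-\tau]_+(1+q).
\]
Multiply \eqref{eq:recip} by $\ell$. Use the first bound on $\ell$ with the term $1-3\theta$, and the second with the remaining term. This gives
\[
\frac\ell{\sigma_j(\bar x)}\le(1-3\theta)L_j+\theta\|\bar z-x^*\|_{P_j}^2+\theta\bar w_j(\bar L_j+1).
\]
Summing over $j$ and applying \eqref{eq:dom}, \eqref{eq:key} and \eqref{eq:w}, we find
\begin{align}
V_\mu(\bar x)&\le(1-\theta)g+(1-3\theta)\cI(x)+\theta\Big(\bar g+\sum_j\bar w_j(\bar L_j+1)+\|\bar z-x^*\|_x^2\Big)\nonumber\\
&\le(1-\theta)V_\mu(x)+405\,\theta m\le(1-\theta/2)N .\label{eq:exact}
\end{align}

\emph{Step 4: the inexact step.}
Let $h\doteq\theta(z-\bar z)$ and $\zeta\doteq\theta/N$. Strong convexity of $\Phi$ gives $\|h\|_x\le\theta N^{-3/2}$. By \eqref{eq:dom}, $|a_j^Th|\le\zeta$ and $\sum_j\|h\|_{P_j}^2\le\zeta^2$. Thus $\sigma_j(x+h)\ge1-2\zeta$. Young's inequality gives
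\[
\sigma_j(x^*)+\|x+h-x^*\|_{P_j}^2\le(1+\zeta)L_j+(1+1/\zeta)\|h\|_{P_j}^2 .
\]
By Lemma~\ref{lem:aux}(ii), $c^Th/\mu\le2\theta$. Consequently,
\[
V_\mu(x+h)\le g+2\theta+\frac{(1+\zeta)\cI(x)+2\zeta}{1-2\zeta}\le g+2\theta+(1+4\zeta)\cI(x)+3\zeta\le N+7\theta .
\]
The point $x^+$ is the midpoint of $\bar x$ and $x+h$, so it lies in $\Omega^\circ$. By convexity of $V_\mu$ and \eqref{eq:exact},
\[
V_\mu(x^+)\le(1-\theta/4)N+7\theta/2\le(1-\theta/5)N .
\]
Statement (ii) follows because $V_{(1-\theta/5)\mu}\le V_\mu/(1-\theta/5)$.
\end{proof}

\subsection{Proof of the results in Section~\ref{sec:model}}\label{pf:model}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
We first show that, whenever $\|h\|_x^2\le1/3$,
\begin{equation}\label{eq:sandwich}
\Psi_\Lambda(z+h)\le\cM(h),\qquad\cM(h/4)\le\tfrac34\Psi_\Lambda(z)+\tfrac14\Psi_\Lambda(z+h).
\end{equation}
The first line of \eqref{eq:model} is convex in $h$ and also occurs in $\Psi_\Lambda(z+h)$. It therefore suffices to compare the penalty terms.

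Fix $j$, and write $\sigma=\sigma_j(z)$, $t=\nabla\sigma_j(z)^Th$ and $q=\|h\|_{P_j}^2\le1/3$. Then $\sigma_j(z+h)=\sigma+t-q$. Since $e^{2/3}<2$, \eqref{eq:w} gives
\[
\psi(\sigma-2q)\le\psi(\sigma)+4qw(\sigma),\qquad\psi(\sigma+q)\le\psi(\sigma)-qw(\sigma)/2 .
\]
By convexity of $\psi$,
\[
\psi(\sigma+t-q)\le\tfrac12\psi(\sigma+2t)+\tfrac12\psi(\sigma-2q)\le\tfrac12\psi(\sigma+2t)+\tfrac12\psi(\sigma)+2qw(\sigma).
\]
This proves the first inequality in \eqref{eq:sandwich}. Next, $\sigma+t/2$ is the midpoint of $\sigma+t-q$ and $\sigma+q$. Hence the $j$th term of $\cM(h/4)$ satisfies
\[
\tfrac12\psi(\sigma+t/2)+\tfrac12\psi(\sigma)+\tfrac18qw(\sigma)\le\tfrac14\psi(\sigma+t-q)+\tfrac34\psi(\sigma).
\]
This proves the second inequality.

Let $\Gamma\doteq\Psi_\Lambda(z)-\Psi_\Lambda^*\le\Lambda/8$. Strong convexity gives $\|z_\Lambda-z\|_x^2\le2\Gamma/\Lambda\le1/4$. So \eqref{eq:sandwich} implies
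\begin{equation}\label{eq:minM}
\min\cM\le\Psi_\Lambda^*+3\Gamma/4 .
\end{equation}
Let $h^\circ$ minimize $\cM$. The model is $\Lambda$-strongly convex and $\cM(0)=\Psi_\Lambda(z)$. Suppose that $\|h^\circ\|_x>1/2$, and put $h'=h^\circ/(2\|h^\circ\|_x)$. Then
\[
\Psi_\Lambda^*\le\cM(h')\le\cM(0)-\frac{\cM(0)-\cM(h^\circ)}{2\|h^\circ\|_x}\le\Psi_\Lambda(z)-\frac{\Lambda\|h^\circ\|_x}4<\Psi_\Lambda(z)-\frac\Lambda8 ,
\]
a contradiction. Thus $\|h^\circ\|_x\le1/2$.

The computed step satisfies $\|h-h^\circ\|_x^2\le2\xi/\Lambda\le\xi$, so $\|h\|_x^2\le1/3$. The first claimed inequality now follows from \eqref{eq:sandwich} and \eqref{eq:minM}. The second holds because $\xi\le\Lambda/32$.
\end{proof}

For the operation count we use the following result \cite[Theorem~42]{LSW}. Let $F:\R^k\to\R$ be convex with a minimizer in a given cube $C$, and let $\eta\in(0,1/2)$. Then a point $p$ with $F(p)-\min F\le\eta(\max_CF-\min F)$ can be found, in expectation, with $\cO(k\ln(k/\eta))$ evaluations of $F$ and a subgradient, and $\cO(k^3\ln^{\cO(1)}(k/\eta))$ other operations.

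\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Write $g_j=\nabla\sigma_j(z)$. Up to an additive constant,
\[
\cM(h)=r^Th+h^THh+\frac12\sum_j\psi\big(\sigma_j(z)+2g_j^Th\big),
\]
where
\[
r=c/\mu+2G(z-x)+\Lambda G(z-y),\qquad H=(1+\Lambda/2)G+2\sum_jw(\sigma_j(z))P_j .
\]
The vectors $r,g_1,\dots,g_m$ and the values $\sigma_j(z)$ need only $\cO(1)$ products with each $Q_j$. The matrix $H$ is a Newton matrix.

Let $B=[r,g_1,\dots,g_m]$, and obtain $Z=H^{-1}B$ from one query. The optimality condition for $\cM$ shows that its minimizer lies in the range of $Z$. This range has dimension $k\le\min\{d,m+1\}$. If $k=0$, we take $h=0$. Otherwise, since $HZ=B$ is known, Gram--Schmidt gives a basis $U\in\R^{d\times k}$ of the range with $U^THU=I$. This takes $\cO(mkd)$ operations and no further query. It remains to minimize
\[
F(p)\doteq(U^Tr)^Tp+\|p\|^2+\frac12\sum_j\psi\big(\sigma_j(z)+2(U^Tg_j)^Tp\big),\qquad p\in\R^k,
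\]
within $\xi$, and to set $h=Up$.

Since $H\succeq G$, we have $\|U^Tb\|\le\|b\|_x^*$ for all $b$. By Lemma~\ref{lem:aux} and the hypotheses, $\|U^Tr\|$ and $\|U^Tg_j\|$ are at most $N^{\cO(1)}$. As $\psi$ is $8N$-Lipschitz, the minimizer of $F$ lies in a known cube of side $N^{\cO(1)}$, on which $F$ varies by at most $N^{\cO(1)}$. Hence the relative accuracy $\eta=N^{-\cO(1)}$ suffices.

The ellipsoid method \cite{NY} attains this accuracy deterministically, in time polynomial in $m$ and without queries. Alternatively, an evaluation of $F$ and $\nabla F$ costs $\cO(mk)$, so the method of \cite{LSW} takes $\cO(mk^2\ln^{\cO(1)}N)$ expected operations. On dense data, the products, the formation of $H$ and the computation of $Z$ cost $\cO(md^2+d^\omega)$. Since $k\le d$, the stated bound follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:prox}}\label{pf:prox}

\begin{proof}
We show by induction that each pass of the loop starts with
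\begin{equation}\label{eq:inv}
\Psi_\Lambda(z)-\Psi_\Lambda^*\le\Lambda/8,\qquad\|z-y\|_x\le1/5 .
\end{equation}
In the first pass, $z=y$ and $N^3\le\Lambda\le2N^3$. By strong convexity and Lemma~\ref{lem:aux}(iii),
\[
\Psi_\Lambda(y)-\Psi_\Lambda^*\le(\|\nabla\Phi(y)\|_x^*)^2/(2\Lambda)\le\Lambda/8 .
\]
Suppose that a pass starts with \eqref{eq:inv}. By Lemma~\ref{lem:model}, after $12$ model steps
\[
\Psi_\Lambda(z)-\Psi_\Lambda^*\le(3/4)^{12}\Lambda/8+4\xi\le\Lambda/200 ,
\]
and so $\|z-z_\Lambda\|_x\le1/10$. If the loop continues, then $\|z-y\|_x\le1/5$ and $\|z_\Lambda-y\|_x\le3/10$. For every $u$ we then have
\begin{align*}
\Psi_{\Lambda/2}(z)-\Psi_{\Lambda/2}(u)&\le\Psi_\Lambda(z)-\Psi_\Lambda(u)+\frac\Lambda4\|u-y\|_x^2\\
&\le\frac\Lambda{200}-\frac\Lambda2\|u-z_\Lambda\|_x^2+\frac\Lambda2\big(\|u-z_\Lambda\|_x^2+\|z_\Lambda-y\|_x^2\big)\le\frac\Lambda{20}.
\end{align*}
Thus \eqref{eq:inv} holds for $\Lambda/2$, which completes the induction.

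There are at most $J+1=\cO(\ln N)$ passes. By Lemma~\ref{lem:model}, all iterates for a given $\Lambda$ lie within $1/2$ of $z_\Lambda$. By \eqref{eq:inv}, they lie within $6/5$ of $y$. Hence the conditions of Lemma~\ref{lem:cost} hold throughout.

After the last $\lceil25\ln N\rceil$ steps,
\[
\frac{\Lambda+2}2\|z-z_\Lambda\|_x^2\le\Psi_\Lambda(z)-\Psi_\Lambda^*\le N^{-7}\Lambda/200+4\xi\le5\xi .
\]
Here we used that $\Psi_\Lambda$ is $(\Lambda+2)$-strongly convex. The same fact and Young's inequality give, for every $u$,
\[
\frac\Lambda2\|u-z\|_x^2\le\frac{\Lambda+2}2\|u-z_\Lambda\|_x^2+\frac\Lambda2\cdot\frac{\Lambda+2}2\|z-z_\Lambda\|_x^2\le\Psi_\Lambda(u)-\Psi_\Lambda^*+\frac{5\Lambda\xi}2 .
\]
As $\Psi_\Lambda(z)\le\Psi_\Lambda^*+5\xi$ and $\Lambda\ge2$, this proves \eqref{eq:three}.

Finally, suppose that $\Lambda>\lambda$. Then the loop ended at a point more than $1/5$ from $y$ and within $1/10$ of $z_\Lambda$. So $\|z_\Lambda-y\|_x>1/10$, and the returned point satisfies $\|z-y\|_x\ge1/10-\sqrt{5\xi}\ge1/12$.
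\end{proof}

\subsection{Proof of Lemma~\ref{lem:mom}}\label{pf:mom}

\begin{proof}
Let $\delta(\cdot)\doteq\Phi(\cdot)-\Phi(\bar z)$, so that $\|\cdot-\bar z\|_x^2\le\delta(\cdot)$. By Lemma~\ref{lem:outer}(i), the first epoch starts with $\delta(u)\le E$. We show that an epoch starting with $\delta(u)\le E$ ends with $\delta(u)\le E/2$.

The choice of $T$ and the range $N^{-3}<E\le N\ln N$ imply
\begin{equation}\label{eq:T}
72E\le T^3\le288E+4,\qquad50T^3\xi\le E,\qquad2\le2T^2\le N^3 .
\end{equation}
Let $W\doteq\delta(u)+\|v-\bar z\|_x^2$. At the start of the epoch, $W\le2E$. Consider an iteration that starts with $W\le3E$, and mark the updated quantities by $+$. Both $u$ and $v$ lie within $\sqrt{3E}$ of $\bar z$, and $\|\bar z-x\|_x^2\le N\ln N$. Hence
\[
\|y-x\|_x\le(1+\sqrt3)\sqrt{N\ln N}\le N/2 ,
\]
and Lemma~\ref{lem:prox} applies with $\lambda=2T^2$.

Take $u'\doteq(1-1/T)u+\bar z/T$. Then
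\[
u'-y=(\bar z-v)/T,\qquad u'-z=(\bar z-v^+)/T,\qquad\delta(u')\le(1-1/T)\delta(u).
\]
Apply \eqref{eq:three} at $u'$ and multiply by $\gamma\doteq2T^2/\Lambda\in(0,1]$. This gives
\[
\gamma\delta(z)+T^2\|z-y\|_x^2+\|v^+-\bar z\|_x^2\le\gamma(1-1/T)\delta(u)+\|v-\bar z\|_x^2+10T^2\xi .
\]
Since $\delta(u^+)\le\gamma\delta(z)+(1-\gamma)\delta(u)$, we obtain
\begin{equation}\label{eq:W}
W^+\le W-\frac{\gamma\delta(u)}T-T^2\|z-y\|_x^2+10T^2\xi .
\end{equation}
By \eqref{eq:T}, the error terms of an epoch sum to at most $E$. So, by induction, $W\le3E$ and \eqref{eq:W} hold in all $5T$ iterations.

Suppose that the epoch ends with $\delta(u)>E/2$. As $\delta(u)$ never increases, this inequality holds throughout the epoch. In each iteration, Lemma~\ref{lem:prox} gives $\gamma=1$ or $T^2\|z-y\|_x^2\ge T^2/144\ge E/(2T)$. In both cases, the two subtracted terms in \eqref{eq:W} sum to at least $E/(2T)$. The final value of $W$ is then at most $2E-5E/2+E=E/2$. This contradicts $W\ge\delta(u)>E/2$.

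The algorithm therefore stops with $\delta(u)\le N^{-3}$. There are $\cO(\ln N)$ epochs, and $E$ decreases geometrically. Hence the epoch lengths sum to $\cO((N\ln N)^{1/3})$. Each iteration takes $\cO(\ln N)$ model steps, which gives the stated count.
\end{proof}

\subsection{Proof of the results in Section~\ref{sec:complexity}}\label{pf:main}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
We have $V_{\mu_0}(x^0)\le N/2+500m=N$. By Lemmas~\ref{lem:outer} and~\ref{lem:mom}, $x^k\in\Omega^\circ$ and $V_{\mu_k}(x^k)\le N$ for all $k$. Thus
\[
c^Tx^k-f^*\le N\mu_k\le2\Delta\exp\big(-k/(10\ln N)\big).
\]
This gives the number of iterations, and Lemma~\ref{lem:mom} bounds the model steps in each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use a standard artificial-variable device. Consider
\begin{equation}\label{eq:ext}
\min_{x,t}\ c^Tx+\Delta t\quad\text{s.t.}\quad s_j(x)+t\,s_j(x^0)\ge0\ \ (1\le j\le m),\quad t\ge0 .
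\end{equation}
This problem has the form \eqref{eq:qcp} with $m+1$ constraints, and its feasible set contains no line. If $(x,t)$ is feasible for it, then $\tilde x\doteq(x+tx^0)/(1+t)$ is feasible for \eqref{eq:qcp} by concavity. Moreover,
\[
0\le(1+t)(c^T\tilde x-f^*)\le c^Tx+\Delta t-f^* .
\]
Hence $(x^*,0)$ is optimal for \eqref{eq:ext}, and an $\epsilon$-solution of \eqref{eq:ext} yields one of \eqref{eq:qcp}.

We start from $(x^0,M)$, whose optimality gap is at most $(1+M)\Delta$. By Assumption~\ref{asp} and concavity, $s_j(x^0)-\nabla s_j(x^0)^T(x^*-x^0)/M\ge0$. Therefore,
\[
s_j(x^*)+\|x^0-x^*\|_{Q_j}^2=s_j(x^0)+\nabla s_j(x^0)^T(x^*-x^0)\le(1+M)s_j(x^0).
\]
The right-hand side is the $j$th slack of \eqref{eq:ext} at $(x^0,M)$. The constraint $t\ge0$ contributes zero to $\cI$. So $\cI(x^0,M)\le m$, and Theorem~\ref{thm:central} applies to \eqref{eq:ext}.

The leading $d\times d$ block of each Newton matrix that we use for \eqref{eq:ext} is a positive definite Newton matrix for \eqref{eq:qcp}. By block elimination, a solve for \eqref{eq:ext} therefore needs only one extra right-hand side. Outside the model steps, the algorithms evaluate slacks, gradients, $\Phi$ and $\|\cdot\|_x$. This takes $\cO(1)$ products with each $Q_j$ per model step. Both bounds now follow from Lemma~\ref{lem:cost}.
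\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Let $x^0$ minimize $\sum_j\|A_jx-y_j\|^2$, and let $S$ be this minimum. If $S=0$, then $x^0$ is optimal. Otherwise, the optimal value $t^*$ of \eqref{eq:group} lies in $[S/m,S]$.

We minimize $t$ subject to $t-\|A_jx-y_j\|^2\ge0$ for all $j$, starting from $(x^0,2S)$. In \eqref{eq:V}, each denominator is at least $S$. Each numerator is at most $t^*+\|A_j(x^0-x^*)\|^2\le5S$. So $\cI(x^0,2S)\le5m$. Apply Theorem~\ref{thm:central} with $\Delta=2S$ and tolerance $\epsilon S/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{pf:lower}

\begin{proof}
We will choose orthonormal vectors $e_0,\dots,e_T$, distinct indices $j_1,\dots,j_T$, and numbers $\rho_1,\dots,\rho_T\in[0,2/m]$. Set $c=-e_0$ and $p_t^\pm=e_{t-1}\pm e_t$. For $1\le k\le T$, let
\[
Q_j^{(k)}\doteq\frac1mI+\sum_{t\le k}\rho_t\,p_t^+(p_t^+)^T+\sum_{t\le k:\,j_t=j}p_t^-(p_t^-)^T,\qquad Q_j\doteq Q_j^{(T)} .
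\]
Since $\sum_tp_t^+(p_t^+)^T\preceq4I$, the first two terms sum to at most $9I/m$. Hence $I/m\preceq Q_j\preceq3I$.

The point $x=\frac12\sum_{t=0}^T(T-t)e_t$ has $\|x\|^2\le T^3/4$. So $x^TQ_jx\le9T^3/(4m)+1/4\le1$ for all $j$, and $f^*\le-T/2$. On the other hand, every feasible $x$ satisfies
\begin{equation}\label{eq:chain}
|(e_{t-1}-e_t)^Tx|\le1,\qquad t=1,\dots,T .
\end{equation}

Fix $e_0$ in advance. When the $k$th query arrives, with weights $\alpha_j$ and vectors $a_j$ and $r_i$, make the following choices.
\begin{itemize}
\item Take $e_k$ orthogonal to $e_0,\dots,e_{k-1}$ and to all vectors in the first $k$ queries.
\item Let $j_k$ be an index of least weight among those not yet used.
\item Set $\rho_k=\alpha_{j_k}/\sum_j\alpha_j$. Then $\rho_k\le1/(m-k+1)\le2/m$.
\end{itemize}
Answer the query as if the matrices were $Q_j^{(k)}$.

Suppose that the algorithm returns $\hat x$ after $K\le T/4-1$ queries. Complete the orthonormal family with vectors $e_{K+1},\dots,e_T$ that are orthogonal to $\hat x$ and to all queried vectors. For $t>K$, take $\rho_t=0$ and any unused index $j_t$. The bound on $d$ permits all these choices.

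We check that the answers are correct for the final instance. The vectors of the $k$th query lie in
\[
S_k\doteq\mathrm{span}\{e_k,\dots,e_T\}^\perp ,
\]
and $Q_j$ agrees with $Q_j^{(k)}$ on $S_k$. So the products are correct. Let $H$ and $H^{(k)}$ be the matrices of this query built from $Q_j$ and $Q_j^{(k)}$, respectively. By the choice of $\rho_k$, the terms with $t=k$ contribute to $H^{(k)}$ the matrix
\[
\alpha_{j_k}\big(p_k^+(p_k^+)^T+p_k^-(p_k^-)^T\big)=2\alpha_{j_k}\big(e_{k-1}e_{k-1}^T+e_ke_k^T\big).
\]
This matrix maps $S_k$ into itself, as does every other term of $H^{(k)}$. Since $H^{(k)}$ is positive definite, $(H^{(k)})^{-1}r_i\in S_k$. As $H$ and $H^{(k)}$ agree on $S_k$, this vector equals $H^{-1}r_i$.

The algorithm therefore returns $\hat x$ on the final instance. If $\hat x$ is feasible, then $e_{K+1}^T\hat x=0$ and \eqref{eq:chain} give $e_0^T\hat x\le K+1\le T/4$. Thus $c^T\hat x\ge f^*/2$, and $c^T\hat x-f^*\ge|f^*|/2\ge T/4\ge1$.
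\end{proof}

\end{document}
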